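\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\asso}{\operatorname{Asso}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\x}{\mathbf{x}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Generalized associahedra for all cluster algebras]{Generalized associahedra for all cluster algebras via wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The $g$-vector fan of a finite type cluster algebra is the normal fan of a polytope, the \emph{generalized associahedron}. In infinite type this fan is no longer complete. Its natural completion is the \emph{scattering fan}, cut out by the scattering diagram of M.~Gross, P.~Hacking, S.~Keel, and M.~Kontsevich.

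In the first part of this paper we attach to every skew-symmetrizable exchange matrix an explicit convex body whose normal fan is the scattering fan. Along the way we prove that the wall functions and the theta functions of every cluster algebra are convergent series. In the second part we compare our construction with the finite type polytopes that S.~Stella built from Coxeter elements.

\section{Introduction}

Generalized associahedra were realized as polytopes by Chapoton, Fomin, and Zelevinsky \cite{CFZ}, starting from a bipartite seed. Hohlweg, Lange, and Thomas \cite{HLT} and Stella \cite{St} treated all acyclic seeds of finite type, and Hohlweg, Pilaud, and Stella \cite{HPS} removed the acyclicity assumption. The set of all realizations, and its relation with Newton polytopes of $F$-polynomials, was studied in \cite{ABHY,BM,PPPP}.

These constructions concern finitely many $g$-vector cones that cover the space. For an arbitrary exchange matrix the $g$-vector cones are only some of the chambers of the cluster scattering diagram \cite{GHKK}. Reading \cite{Re} showed that this diagram cuts out a complete fan. The fan is well understood in affine type \cite{RSp,RSt}. In general its walls can be dense in open sets, and no list of them is known.

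Convex models beyond finite type are available when the walls come from representations. Each module over an algebra has a Harder--Narasimhan polytope \cite{BKT}, and sums of these polytopes realize fans of stability conditions \cite{AHIKM,Fei}. Together with Bridgeland's theorem \cite{Br}, this yields a convex model for the scattering fan of an acyclic quiver. That argument requires the cluster scattering diagram to be the stability diagram of an algebra, and such a description is not available for general exchange matrices.

Our first goal is to construct generalized associahedra with no hypothesis on the exchange matrix.

\begin{theorem}\label{thm:intro}
Let $B$ be any skew-symmetrizable $n\times n$ integer matrix, and let $y_1,\dots,y_n$ be positive numbers below an explicit bound. There is an $n$-dimensional compact convex set $\asso_y(B)$ with the following properties.
\begin{enumerate}
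\item Its normal fan is the scattering fan of $B$.
\item Each cluster variable $x$ gives a facet, with inequality $\langle g_x,\bullet\rangle\le\log F_x(y)$. Each cluster gives a simple vertex, and each exchange gives an edge. If the $g$-vector cones are dense, as in finite and affine type, these inequalities define $\asso_y(B)$.
\item At each general point of a wall, the wall function converges at the point obtained by transporting $y$ to the wall. The logarithm of its value is the length of the dual edge.
\item For each $k$, the walls of order at most $k$ form the codimension one skeleton of the normal fan of a rational polytope.
\end{enumerate}
\end{theorem}

Precise statements are given in Theorems \ref{thm:finite}, \ref{thm:fan}, and \ref{thm:clusters}. The idea is that a scattering diagram glues many coordinate charts. Fix one positive point and record the logarithms of its coordinates in every chart. Crossing a wall moves the resulting vector along the normal to that wall, and positivity of the wall function decides in which sense. So these vectors behave like the vertices of a convex set.

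Wall functions are defined only as formal series, so this idea needs an estimate. Our second goal is to supply it (Theorem \ref{thm:conv}). We bound the coefficients of all wall functions by counting spanning trees. The same bound shows that all theta functions of $B$ converge on a common polydisc, including those that are not Laurent polynomials.

We do not classify all realizations of the scattering fan, and our bound on $y$ is not meant to be optimal. For large $y$ we prove only the statement about the $g$-vector fan, Theorem \ref{thm:clusters}(1).

Section \ref{sec:prelim} fixes notation and states the results. Section \ref{sec:v} studies the series that will give the vertices, and Section \ref{sec:finite} treats diagrams of finite order. The estimates are in Section \ref{sec:tech}, and Section \ref{sec:main} completes the proofs. Section \ref{sec:stella} contains the comparison with \cite{St}.

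\section{Preliminaries}\label{sec:prelim}

Let $B=(b_{ij})$ be an $n\times n$ integer matrix, and let $d_i$ be positive integers with $d_ib_{ij}=-d_jb_{ji}$. Let $Q$ and $P$ be lattices with bases $\{\alpha_i\}$ and $\{\omega_i\}$, paired by $\langle\omega_i,\alpha_j\rangle=d_i\delta_{ij}$. Set
\[
B\alpha_j:=\sum_i b_{ij}\omega_i,\qquad \Omega(\gamma,\beta):=\langle B\gamma,\beta\rangle .
\]
The form $\Omega$ is skew-symmetric. Write $|\bullet|$ for the $\ell^1$-norm on $Q_\R$, and $Q_+$ for the set of nonzero vectors of $Q$ with nonnegative coordinates. For $\beta\in Q_+$, let $\beta^\vee$ be the smallest positive multiple of $\beta$ in $\bigoplus_i\Z\,\alpha_i/d_i$. We will use the constants
\[
M:=\max\{1,\ d_i|b_{ij}|\},\qquad R:=e\,(nM+1).
\]
Thus $|\Omega(\gamma,\beta)|\le M|\gamma||\beta|$.

Each cluster variable $x$ of the cluster algebra with principal coefficients at $B$ has a $g$-vector $g_x\in P$ and an $F$-polynomial $F_x$ \cite{FZ4}. For a cluster $\x$, let $C_\x\subset P_\R$ be the cone spanned by its $g$-vectors.

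Consider the ring $\R[P][[y_1,\dots,y_n]]$, with monomials $z^\lambda y^\gamma$ of degree $|\gamma|$. A \emph{wall} is a pair $(\mathfrak d,f)$. Here $\mathfrak d$ is a closed rational polyhedral cone spanning $\beta^\perp\subset P_\R$, for a primitive $\beta\in Q_+$, and $f$ is a series in $y^\beta$ with constant term $1$. Crossing the wall from the side where $\beta$ is positive to the other side gives the automorphism
\begin{equation}\label{eq:cross}
z^\lambda y^\gamma\longmapsto z^\lambda y^\gamma f^{\langle\lambda+B\gamma,\beta^\vee\rangle}.
\end{equation}
Crossing it the other way gives the inverse. A \emph{scattering diagram} is a set of walls of which only finitely many are nontrivial modulo each degree. The \emph{path-ordered product} of a path is the composition of its crossings, with the first crossing on the right. The diagram is \emph{consistent} if this product depends only on the endpoints.

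A point of $P_\R$ is \emph{general} if it lies on no hyperplane $\beta^\perp$ with $\beta\in Q_+$. A point $\xi$ is \emph{general on $\beta^\perp$} if this is the only such hyperplane containing it. In that case we take $\beta$ primitive and write $f_\xi$ for the product of the functions of the walls through $\xi$. Two diagrams are \emph{equivalent} if they have the same functions $f_\xi$. A segment is \emph{general} if its endpoints are general and none of its points lies on two of the hyperplanes. General segments are dense among all segments.

For a consistent diagram and a general point $\theta$, let $\p_\theta$ be the path-ordered product from $\theta$ to the positive chamber $\sum_i\R_{>0}\omega_i$. We rely on the following results.

\begin{theorem}[\cite{GHKK}]\label{thm:GHKK}
There is a consistent scattering diagram $\D$ with these properties.
\begin{enumerate}
\item All its wall functions have the form $(1+y^\gamma)^m$, with $m$ a positive integer.
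\item It is equivalent to a diagram that consists of the walls $(\alpha_i^\perp,1+y_i)$ and of walls $\mathfrak d\subset\beta^\perp$ with $B\beta\notin\mathfrak d$.
\item The $g$-vectors of each cluster $\x$ form a basis of $P$, and each $F_x$ has constant term $1$. If $x\in\x$ and $\theta\in C_\x$ is general, then $\p_\theta(z^{g_x})=z^{g_x}F_x(y)$.
\item Each $\lambda\in P$ has a theta function $\vartheta_\lambda\in z^\lambda\Z[[y]]$, in which $z^\lambda$ has coefficient $1$. If $\beta\in Q_+$ and $\theta$ is general and close enough to $\lambda+B\beta$, then $z^\lambda y^\beta$ does not occur in $\p_\theta^{-1}(\vartheta_\lambda)$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are Theorems 1.13 and 1.12 of \cite{GHKK}. Part (3) is contained in Sections 4 and 5 there; see also \cite{NZ}. Part (4) combines Theorem 3.5 there with an observation from the proof of Proposition 6.4: a broken line that ends close to its final exponent has not bent. We also use positivity of the Laurent phenomenon. Each cluster variable is a Laurent polynomial in each cluster, and the coefficients are polynomials in the frozen variables with nonnegative integer coefficients (\cite[Proposition 11.2]{FZ2} and \cite[Theorem 4.10]{GHKK}).

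Let $\D_k\subset P_\R$ be the union of the walls of $\D$ whose function has a nonconstant term of degree at most $k$.

\begin{theorem}\label{thm:finite}
For each $k\ge1$ there is an $n$-dimensional rational polytope $\asso^k(B)\subset Q_\R$ such that $\D_k$ is the union of the codimension one cones of its normal fan.
\end{theorem}

The central object of the paper is the logarithm of $\p_\theta$. By \eqref{eq:cross}, there is a unique series
\[
v(\theta)=\sum_{\gamma\in Q_+}v_\gamma(\theta)\,y^\gamma,\qquad v_\gamma(\theta)\in Q_\R,
\]
such that
\begin{equation}\label{eq:v}
\p_\theta(z^\lambda)=z^\lambda\exp\langle\lambda,v(\theta)\rangle\qquad\text{for all }\lambda\in P.
\end{equation}
For $\xi$ general on $\beta^\perp$, define numbers $c_\gamma(\xi)$, indexed by the positive integer multiples $\gamma$ of $\beta$, by
\begin{equation}\label{eq:c}
\beta^\vee\log f_\xi=\sum_\gamma c_\gamma(\xi)\,\gamma\,y^\gamma .
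\end{equation}

\begin{theorem}\label{thm:conv}
The following hold for every $B$.
\begin{enumerate}
\item For each $k\ge1$,
\[
\sum_{|\gamma|=k}\ \sup_\xi|c_\gamma(\xi)|\ \le\ \frac1{Mk^2}\binom{nMk+k-1}{k}\ \le\ \frac{R^k}{Mk^2}.
\]
\item We have $\displaystyle M\sum_{\gamma\in Q_+}(4R)^{-|\gamma|}\sup_\theta|v_\gamma(\theta)|\le\log2$.
\item Every theta function $\vartheta_\lambda$ converges absolutely when all $|y_i|<1/R$.
\end{enumerate}
\end{theorem}

\begin{remark}
Kontsevich and Soibelman studied analytic wall-crossing data in \cite{KS2}. We are not aware of an earlier convergence theorem for arbitrary cluster scattering diagrams. Our proof adapts several known devices: the factorization and initial data formalism of \cite{KS1}, the square-zero variables of \cite{GPS}, the attractor flow as used in \cite{AB,Mo}, and the count of stable trees from quiver localization \cite{RSW}.
\end{remark}

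Call $y\in\R_{>0}^n$ \emph{small} if $y_i\le1/(4R)$ for all $i$. For small $y$ each $v(\theta)$ is a point of $Q_\R$, and we define
\[
\asso_y(B):=\overline{\operatorname{conv}}\,\{v(\theta)\mid\theta\text{ general}\}.
\]

We recall the scattering fan from \cite{Re}. The \emph{rampart} of $\beta$ is the union of the walls of $\D$ that lie in $\beta^\perp$. Two points are in the same \emph{$\D$-class} if they are joined by a path along which the set of ramparts containing the moving point does not change. The \emph{scattering fan} consists of the closures of the $\D$-classes and their faces.

For a compact convex set $K\subset Q_\R$, let $K^\theta$ be the face on which $\theta$ is maximal. The normal cones of $K$ are the closures of the fibers of $\theta\mapsto K^\theta$. Together with their faces they form the \emph{normal fan} of $K$.

Each coefficient $v_\gamma$ is constant on the regions of a finite hyperplane arrangement. So at a point $\xi$ general on $\beta^\perp$ there are limits $v(\xi^+)$ and $v(\xi^-)$, taken from the sides where $\beta$ is positive and negative. We regard $f_\xi$ as a series in one variable and put
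\[
Y_\xi:=y^\beta\exp\Omega\bigl(\beta,v(\xi^-)\bigr).
\]

\begin{theorem}\label{thm:fan}
Let $y$ be small.
\begin{enumerate}
\item The set $\asso_y(B)$ is compact and $n$-dimensional. Two vectors expose the same face of it if and only if they lie in the same $\D$-class. Hence its normal fan is the scattering fan.
\item If $\xi$ is general on $\beta^\perp$, then $f_\xi$ converges at $Y_\xi$. The face exposed by $\xi$ is the segment from $v(\xi^-)$ to $v(\xi^+)$, and
\[
v(\xi^+)-v(\xi^-)=\beta^\vee\log f_\xi(Y_\xi).
\]
\item Let $v_-$ be the value of $v$ on the negative chamber. For every general segment from the negative chamber to the positive chamber,
\begin{equation}\label{eq:mcshane}
\sum_\xi\beta^\vee\log f_\xi(Y_\xi)=-v_- ,
\end{equation}
where $\xi$ runs over the points at which the segment meets walls.
\end{enumerate}
\end{theorem}

The series in \eqref{eq:mcshane} has positive terms and may be indexed by a dense set of points, as in McShane's identity \cite{Mc}. It says that the edges account for the whole displacement along the corresponding path on the boundary.

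The part of the boundary that belongs to the cluster complex can be described for every positive $y$. Let
\[
\asso^{\rm cl}_y(B):=\{a\in Q_\R\mid\langle g_x,a\rangle\le\log F_x(y)\text{ for all cluster variables }x\}.
\]
For a cluster $\x$, let $v_\x$ be the point at which the inequalities indexed by $\x$ are equalities.

\begin{theorem}\label{thm:clusters}
Let $y\in\R^n_{>0}$.
\begin{enumerate}
\item Each $v_\x$ lies in $\asso^{\rm cl}_y(B)$, and it satisfies strictly the inequalities indexed by $x\notin\x$. Let $K\subset\asso^{\rm cl}_y(B)$ be any closed convex set containing all the $v_\x$. Then $v_\x$ is a vertex of $K$ with normal cone $C_\x$, adjacent clusters span an edge of $K$, and each cluster variable defines a facet of $K$.
\item If $y$ is small, then $\asso_y(B)$ is such a set $K$. If moreover the cones $C_\x$ have dense union, then $\asso_y(B)=\asso^{\rm cl}_y(B)$.
\end{enumerate}
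\end{theorem}

\begin{remark}
In finite type the cones $C_\x$ cover $P_\R$, so part (1) gives a short proof of the polytopality theorem of \cite{HPS}. The cones are dense in affine type \cite{RSp}, and for all marked surfaces except closed surfaces with one puncture \cite{Yu}.
\end{remark}

We illustrate the results in three cases, with all $d_i=1$ and coordinates $a_i=\langle\omega_i,a\rangle$. For $n=2$ and $b_{12}=1$ we get the pentagon
\begin{gather*}
a_1\le0,\qquad a_2\le0,\qquad -a_2\le\log(1+y_2),\\
a_2-a_1\le\log(1+y_1),\qquad -a_1\le\log(1+y_1+y_1y_2).
\end{gather*}

For $n=2$ and $b_{12}=2$, put $\nu=\omega_2-\omega_1$ and $\delta=\alpha_1+\alpha_2$. The $g$-vectors $\omega_2+k\nu$ have $F$-polynomials $F_0=1$, $F_1=1+y_1$, and
\[
F_{k+1}=(1+y_1+y_1y_2)F_k-y_1y_2F_{k-1}.
\]
So the support function takes the value $\log\mu$ at $\nu$, where $\mu$ is the larger characteristic root of this recursion. The ray of $\nu$ is a wall with function $(1-y^\delta)^{-2}$, and $B\delta=-2\nu$. Therefore $\asso_y(B)$ is an infinite polygon whose two sequences of cluster edges converge to the ends of one further edge, with vector $-2\log(1-y_1y_2/\mu^2)\,\delta$.

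For the Markov quiver and $y=(1,1,1)$, the numbers $F_x(y)$ are the Markov numbers. Theorem \ref{thm:clusters} makes their logarithms the support numbers of a three-dimensional convex set. A related convexity, for lengths of simple geodesics, is due to McShane and Rivin \cite{MR}.

\section{The series $v(\theta)$}\label{sec:v}

In this section $y$ is a formal variable.

\begin{proposition}\label{prop:jump}
If $\xi$ is general on $\beta^\perp$, then
\[
v(\xi^+)-v(\xi^-)=\beta^\vee\log f_\xi(Y_\xi).
\]
\end{proposition}

\begin{proof}
Every automorphism \eqref{eq:cross} fixes $z^{-B\gamma}y^\gamma$. So \eqref{eq:v} gives
\[
\p_\theta(y^\gamma)=y^\gamma\exp\Omega(\gamma,v(\theta)).
\]
Work modulo a fixed degree, and choose general points $\theta^\pm$ close to $\xi$ on the two sides. A path from $\theta^+$ to the positive chamber may pass through $\theta^-$. By consistency,
\[
\p_{\theta^+}(z^\lambda)=\p_{\theta^-}\bigl(z^\lambda f_\xi^{\langle\lambda,\beta^\vee\rangle}\bigr)
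=z^\lambda\exp\langle\lambda,v(\theta^-)\rangle\,f_\xi(Y_\xi)^{\langle\lambda,\beta^\vee\rangle}.
\]
Now take logarithms.
\end{proof}

Summing over a general segment from $\theta$ to $\theta'$, we get
\begin{equation}\label{eq:sum}
v(\theta')-v(\theta)=\sum_\xi\pm\,\beta^\vee\log f_\xi(Y_\xi),
\end{equation}
where the sign is that of $\langle\theta'-\theta,\beta\rangle$. Each hyperplane contributes at most once. Along mutation sequences this is a logarithmic form of Gupta's product formula for $F$-polynomials \cite{Gu}. Similar transported variables appear in the formal dilogarithm identities of \cite{Na}.

By Proposition \ref{prop:jump}, the jump of $v_\gamma$ across a hyperplane is normal to that hyperplane, and it vanishes off $\D_{|\gamma|}$. Hence $\theta\mapsto\langle\theta,v_\gamma(\theta)\rangle$ extends to a continuous, piecewise linear function
\[
h_\gamma:P_\R\longrightarrow\R .
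\]
It has gradient $v_\gamma$, and it is linear on each component of the complement of $\D_{|\gamma|}$.

\section{The finite order case}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
For $t>0$ set
\[
h^{(k)}:=\sum_{|\gamma|\le k}t^{|\gamma|}h_\gamma .
\]
When we pass to the positive side of $\beta^\perp$ at $\xi$, the gradient of $h^{(k)}$ changes by $w_\xi(t)\beta^\vee$. Here $w_\xi(t)$ is the part of degree at most $k$ of $\log f_\xi(Y_\xi)$, evaluated at $y_1=\dots=y_n=t$. Only finitely many polynomials $w_\xi$ occur.

If $\xi\notin\D_k$, then $w_\xi=0$. If $\xi\in\D_k$, Theorem \ref{thm:GHKK}(1) gives $f_\xi=1+my^{j\beta}+\cdots$ with $m>0$ and $j|\beta|\le k$. Since $Y_\xi=y^\beta(1+\cdots)$, the lowest term of $w_\xi$ is $mt^{j|\beta|}$. Fix a rational $t>0$ at which all the nonzero $w_\xi$ are positive.

Then $h^{(k)}$ is convex on every general segment, and so it is convex. It is the support function of the convex hull of its finitely many gradients, which are rational. Call this polytope $\asso^k(B)$. Since $h^{(k)}$ bends at $\xi$ exactly when $\xi\in\D_k$, the codimension one cones of the normal fan have union $\D_k$. Finally, $\D_k$ contains each $\alpha_i^\perp$. So the polytope has an edge parallel to each $\alpha_i$, and it is $n$-dimensional.
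\end{proof}

\begin{remark}
Apart from the statements on dimension and rationality, this proof applies to any consistent diagram in which the lowest nonconstant term of each $f_\xi\ne1$ is positive.
\end{remark}

\begin{lemma}\label{lem:classes}
Two vectors lie in the same $\D$-class if and only if they expose the same face of $\asso^k(B)$ for every $k$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:finite}, $\theta$ lies in the rampart of $\beta$ if and only if $\asso^k(B)^\theta$ has an edge parallel to $\beta$ for some $k$. If two vectors expose the same face for every $k$, so does each point between them. The set of ramparts is then constant on the segment joining them.

Conversely, take a path on which the set of ramparts is constant, and fix $k$. Let a point $\theta_0$ of the path expose the face $E$ of $\asso^k(B)$. A nearby point $\theta$ of the path exposes a face $E'\subset E$. Suppose that $E'\ne E$. Then some edge of $E$ has exactly one endpoint in $E'$. If this edge is parallel to $\beta$, then $\langle\theta,\beta\rangle\ne0$. But $\theta_0$ lies in the rampart of $\beta$, and hence so does $\theta$, a contradiction. So the exposed face is locally constant along the path, and therefore constant.
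\end{proof}

\section{Some technical results}\label{sec:tech}

We need to vary the lattice, so we start in a more general setting. Let $\Lambda$ be a lattice with a basis and a real skew-symmetric form $\Omega$. Let $\Lambda_+$ be the set of its nonzero nonnegative vectors, and let $L\subset\Lambda_+$ be a finite order ideal for the coordinatewise order. Let $\g$ be the nilpotent Lie algebra with basis $\{\partial_\beta\}_{\beta\in L}$ and bracket
\[
[\partial_\beta,\partial_\gamma]=\Omega(\gamma,\beta)\,\partial_{\beta+\gamma},
\]
where $\partial_\beta=0$ for $\beta\notin L$. We allow coefficients in any commutative $\R$-algebra, and we write $G=\exp\g$.

A linear form $\theta$ on $\Lambda_\R$ splits $\g$ into subalgebras $\g_+$, $\g_0$, $\g_-$ according to the sign of $\theta(\beta)$. Solving degree by degree, each $\Gamma\in G$ factors uniquely as
\[
\Gamma=\Gamma_+\Gamma_0\Gamma_-,\qquad\log\Gamma_\bullet\in\g_\bullet ,
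\]
and the factors depend polynomially on $\Gamma$. If $\theta(\beta)=0$, let $c_\beta(\Gamma,\theta)$ be the coefficient of $\partial_\beta$ in $\log\Gamma_0$. The \emph{initial data} of $\Gamma$ are the numbers
\[
\iota_\beta(\Gamma):=c_\beta\bigl(\Gamma,\Omega(\beta,\bullet)\bigr).
\]

Call $\theta\in\beta^\perp$ \emph{inert for $\beta$} if $\Omega(\gamma,\gamma')=0$ whenever $\gamma,\gamma'\in\Lambda_+\cap\theta^\perp$ and $\gamma+\gamma'=\beta$. The form $\Omega(\beta,\bullet)$ is inert for $\beta$, and so is any point general on $\beta^\perp$.

\begin{lemma}\label{lem:local}
Let $\theta\in\beta^\perp$, and let $\theta'\in\beta^\perp$ be close to $\theta$.
\begin{enumerate}
\item We have $c_\beta(\Gamma,\theta')=c_\beta(\Gamma_0,\theta')$, where $\Gamma_0$ is the middle factor at $\theta$.
\item If $\theta$ is inert for $\beta$, then $c_\beta(\Gamma,\theta')=c_\beta(\Gamma,\theta)$.
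\item The map $\Gamma\mapsto(\iota_\beta(\Gamma))_{\beta\in L}$ is a bijection with polynomial inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
On $L$, the form $\theta'$ has the sign of $\theta$ wherever $\theta$ is nonzero. So factoring $\Gamma_0$ at $\theta'$ produces the factorization of $\Gamma$ at $\theta'$. This gives (1).

If $\theta$ is inert, the coefficient of $\partial_\beta$ vanishes on $[\g_0,\g_0]$. Composed with $\log$, it is therefore additive on $\exp\g_0$. It vanishes on the two outer factors of $\Gamma_0$ at $\theta'$, and (2) follows.

For (3), note that $\iota_\beta(\Gamma)$ is the coefficient of $\partial_\beta$ in $\log\Gamma$, plus a polynomial in the coefficients of the $\partial_\gamma$ with $\gamma<\beta$.
\end{proof}

The key case is the one in which each basis vector is used at most once. Let $\Lambda=\Z^s$, and let $L$ consist of the nonempty subsets of $\{1,\dots,s\}$, identified with their indicator vectors. Let $\Gamma^\circ$ have initial data $1$ on the singletons and $0$ on all other subsets. Call $\theta\in S^\perp$ \emph{generic for $S$} if $\theta(T)\ne0$ for all $\emptyset\ne T\subsetneq S$.

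\begin{lemma}\label{lem:thin}
If $\theta$ is generic for $S$, then
\[
0\le c_S(\Gamma^\circ,\theta)\le\sum_{\mathcal T}\ \prod_{\{r,r'\}\in\mathcal T}|\Omega(r,r')|,
\]
where $\mathcal T$ runs over the trees with vertex set $S$.
\end{lemma}

\begin{proof}
Write $c_S(\theta)$ for $c_S(\Gamma^\circ,\theta)$. It does not change if we discard the subsets not contained in $S$.

Give an arrow $r\to r'$ the weight $\max\{\Omega(r,r'),0\}$, and give an oriented tree the product of the weights of its arrows. Call an oriented tree on $S$ \emph{stable} if, after any one arrow is deleted, $\theta$ is positive on the component containing the tail of that arrow. Let $\tau_S(\theta)$ be the total weight of the stable trees. At most one orientation of an edge has nonzero weight. So it suffices to prove that $0\le c_S(\theta)\le\tau_S(\theta)$. We use induction on $|S|$. For a singleton both numbers are $1$.

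Both functions are locally constant on the generic points of $S^\perp$. We compare their jumps. Let $S=T\sqcup U$, and let $\theta_1$ vanish on $T$ and $U$ but on no other proper nonempty subset of $S$. Then $\theta_1$ is generic for $T$ and for $U$. The middle factor of $\Gamma^\circ$ at $\theta_1$ is
\[
\exp(c_T\partial_T+c_U\partial_U+c\,\partial_S),\qquad c_T=c_T(\theta_1),\quad c_U=c_U(\theta_1).
\]
Let $c'$ and $c''$ be the values of $c_S$ just on the sides $\theta(T)>0$ and $\theta(T)<0$. By Lemma \ref{lem:local}(1), the middle factor equals both
\[
e^{c_T\partial_T}e^{c'\partial_S}e^{c_U\partial_U}\qquad\text{and}\qquad e^{c_U\partial_U}e^{c''\partial_S}e^{c_T\partial_T}.
\]
The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:cjump}
c'-c''=\Omega(T,U)\,c_T(\theta_1)\,c_U(\theta_1).
\end{equation}

A tree changes its stability at $\theta_1$ exactly when it consists of a stable tree on $T$, a stable tree on $U$, and one arrow between them. It is stable on the side $\theta(T)>0$ if this arrow leaves $T$, and on the other side if it leaves $U$. The weights of the arrows from $T$ to $U$, minus those of the arrows from $U$ to $T$, add up to $\Omega(T,U)$. Hence, with the same notation,
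\begin{equation}\label{eq:tjump}
\tau'-\tau''=\Omega(T,U)\,\tau_T(\theta_1)\,\tau_U(\theta_1).
\end{equation}

Now join $\theta$ by a segment to a generic point $\theta_0\in S^\perp$ close to $\Omega(S,\bullet)$. Choose $\theta_0$ so that the segment crosses the hyperplanes $T^\perp\cap S^\perp$ one at a time. By Lemma \ref{lem:local}(2),
\[
c_S(\theta_0)=\iota_S(\Gamma^\circ)=0\le\tau_S(\theta_0).
\]
Move from $\theta_0$ to $\theta$. A crossing with $\Omega(T,U)=0$ changes nothing. At any other crossing, name $T$ and $U$ so that $\Omega(T,U)>0$. Then $\Omega(S,T)=-\Omega(T,U)<0$, so $\theta_0(T)<0$. The segment therefore crosses from the side $\theta(T)<0$ to the side $\theta(T)>0$. By \eqref{eq:cjump}, \eqref{eq:tjump}, and induction, the jump of $c_S$ is nonnegative and at most the jump of $\tau_S$.
\end{proof}

We return to arbitrary $\Lambda$ and $L$.

\begin{proposition}\label{prop:trees}
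Let $\Gamma\in G$ have real coefficients, and let $\xi$ be inert for $\beta\in L$. Then
\[
|c_\beta(\Gamma,\xi)|\le\sum_{s\ge1}\frac1{s!}\sum_{\beta_1+\dots+\beta_s=\beta}\ \prod_{r=1}^s|\iota_{\beta_r}(\Gamma)|\ \sum_{\mathcal T}\ \prod_{\{r,r'\}\in\mathcal T}|\Omega(\beta_r,\beta_{r'})|,
\]
where $\mathcal T$ runs over the trees on $\{1,\dots,s\}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:local}(3), $c_\beta(\Gamma,\xi)$ is a polynomial in the initial data, with no constant term. Taylor's formula writes it as
\[
\sum_{s\ge1}\frac1{s!}\sum_{\beta_1,\dots,\beta_s\in L}A(\beta_1,\dots,\beta_s)\prod_{r=1}^s\iota_{\beta_r}(\Gamma).
\]
To compute $A(\beta_1,\dots,\beta_s)$, work over $\R[\epsilon_1,\dots,\epsilon_s]/(\epsilon_1^2,\dots,\epsilon_s^2)$. Evaluate the polynomial at the initial data
\begin{equation}\label{eq:eps}
\iota_\gamma=\sum_{r:\ \beta_r=\gamma}\epsilon_r ,
\end{equation}
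and take the coefficient of $\epsilon_1\cdots\epsilon_s$.

Map $\Z^s$ to $\Lambda$ by sending the $r$-th basis vector to $\beta_r$, and pull back $\Omega$. Write $\tilde\theta$ for the pullback of a linear form $\theta$. Put $\beta_S=\sum_{r\in S}\beta_r$ and $\epsilon_S=\prod_{r\in S}\epsilon_r$. Then $\varphi(\partial_S):=\epsilon_S\partial_{\beta_S}$ defines a homomorphism of Lie algebras. It carries the factorization at $\tilde\theta$ to the factorization at $\theta$. So
\begin{equation}\label{eq:push}
c_\gamma(\varphi(\Gamma^\circ),\theta)=\sum_{S:\ \beta_S=\gamma}\epsilon_S\,c_S(\Gamma^\circ,\tilde\theta).
\end{equation}
For $\theta=\Omega(\gamma,\bullet)$ and $\beta_S=\gamma$ we have $\tilde\theta=\Omega(S,\bullet)$. Hence $\varphi(\Gamma^\circ)$ has the initial data \eqref{eq:eps}.

Apply \eqref{eq:push} with $\gamma=\beta$ and $\theta=\xi$. We find that $A(\beta_1,\dots,\beta_s)=0$ unless $\sum_r\beta_r=\beta$. In that case it equals $c_S(\Gamma^\circ,\tilde\xi)$ with $S=\{1,\dots,s\}$. The form $\tilde\xi$ is inert for $S$, because $\xi$ is inert for $\beta$. By Lemma \ref{lem:local}(2) we may replace $\tilde\xi$ by a nearby generic form, and Lemma \ref{lem:thin} finishes the proof.
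\end{proof}

We apply this to $\D$. Take $\Lambda=Q$ and $L=\{\gamma\in Q_+\mid|\gamma|\le k\}$. The Lie algebra acts faithfully on series modulo degree $k+1$ by the derivations
\begin{equation}\label{eq:action}
\partial_\beta(z^\lambda y^\gamma)=\langle\lambda+B\gamma,\beta\rangle\,z^\lambda y^{\gamma+\beta}.
\end{equation}
By \eqref{eq:c}, the crossing \eqref{eq:cross} at $\xi$ is $\exp\sum_\gamma c_\gamma(\xi)\partial_\gamma$.

Let $\Gamma^B\in G$ be the path-ordered product from the positive chamber to the negative chamber. We can compute it along a line $\xi+u\rho$, where $\rho$ is a suitable point of the positive chamber and $u$ decreases. The walls $\gamma^\perp$ met before $\xi$ have $\langle\xi,\gamma\rangle<0$, and those met after $\xi$ have $\langle\xi,\gamma\rangle>0$. So this line exhibits the factorization of $\Gamma^B$ at $\xi$. Therefore
\[
c_\gamma(\Gamma^B,\xi)=c_\gamma(\xi).
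\]
In the same way, the factorization at a general point $\theta$ has $\Gamma^B_0=1$ and $\Gamma^B_-=\p_\theta^{-1}$. Theorem \ref{thm:GHKK}(2) and Lemma \ref{lem:local}(2) now give
\begin{equation}\label{eq:initial}
\iota_{j\alpha_i}(\Gamma^B)=\frac{(-1)^{j-1}}{d_ij^2},\qquad \iota_\gamma(\Gamma^B)=0\ \text{ for all other }\gamma .
\end{equation}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
(1) Use Proposition \ref{prop:trees} and \eqref{eq:initial}. Only tuples with $\beta_r=j_r\alpha_{i_r}$ contribute, and for these $|\Omega(\beta_r,\beta_{r'})|\le Mj_rj_{r'}$. The weighted Cayley formula is
\[
\sum_{\mathcal T}\ \prod_{\{r,r'\}\in\mathcal T}j_rj_{r'}=j_1\cdots j_s\,(j_1+\dots+j_s)^{s-2}.
\]
So the sum in (1) is at most
\[
\sum_{s\ge1}\frac{M^{s-1}k^{s-2}}{s!}\,[t^k]\Bigl(n\sum_{j\ge1}\frac{t^j}{j}\Bigr)^s=\frac1{Mk^2}\,[t^k](1-t)^{-nMk}.
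\]
This is the stated binomial bound. The binomial coefficient is at most $((nM+1)k)^k/k!\le R^k$.

(2) Let $V(t)=\sum_\gamma t^{|\gamma|}\sup_\theta|v_\gamma(\theta)|$, and write $\preceq$ for coefficientwise inequality. Join a general point $\theta$ to the positive chamber, where $v=0$, by a general segment. By \eqref{eq:sum} and \eqref{eq:c}, $v(\theta)$ is a sum of terms
\begin{equation}\label{eq:terms}
\pm\,c_\gamma(\xi)\,\gamma\,y^\gamma\exp\Omega(\gamma,v(\xi^-)),
\end{equation}
with at most one term for each $\gamma\in Q_+$. Hence, by (1),
\[
MV\preceq\sum_{k\ge1}\frac1k\,R^kt^ke^{kMV}=-\log\bigl(1-Rte^{MV}\bigr).
\]
So $U=e^{MV}$ satisfies $U\preceq1/(1-RtU)$. By induction on the degree, $U$ is dominated by the solution of the corresponding equation, which is the Catalan series in $Rt$. That series has the value $2$ at $Rt=1/4$.

(3) Take $\Lambda=Q\oplus\Z\alpha_0$, and extend the form by $\Omega(\alpha_0,\beta)=\langle\lambda,\beta\rangle$ for $\beta\in Q$. Enlarge $L$ by $\alpha_0$ and by the vectors $\alpha_0+\gamma$ with $\gamma\in L$. The new basis vectors span an abelian ideal. Identify $\partial_{\alpha_0+\gamma}$ with $z^\lambda y^\gamma$. The adjoint action on this ideal is then \eqref{eq:action}.

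Let $\Gamma=\Gamma^B\exp(\vartheta_\lambda)$. For general $\theta\in P_\R$,
\[
\Gamma=\Gamma^B_+\,\exp\bigl(\p_\theta^{-1}(\vartheta_\lambda)\bigr)\,\Gamma^B_- .
\]
Given $\beta$, extend $\theta$ to a form $\theta^\beta$ on $\Lambda_\R$ that vanishes on $\alpha_0+\beta$. Splitting the middle term by the signs of $\theta^\beta$ gives the factorization of $\Gamma$ at $\theta^\beta$. So $c_{\alpha_0+\beta}(\Gamma,\theta^\beta)$ is the coefficient of $z^\lambda y^\beta$ in $\p_\theta^{-1}(\vartheta_\lambda)$.

As $\theta$ tends to $\lambda+B\beta$, the form $\theta^\beta$ tends to $\Omega(\alpha_0+\beta,\bullet)$. By Theorem \ref{thm:GHKK}(4) and Lemma \ref{lem:local}(2), the initial data of $\Gamma$ are \eqref{eq:initial} together with $\iota_{\alpha_0}=1$ and $\iota_{\alpha_0+\beta}=0$ for $\beta\in Q_+$.

Take $\theta$ in the positive chamber. Then $\theta^\beta$ vanishes on no element of $Q_+$, so it is inert for $\alpha_0+\beta$ and Proposition \ref{prop:trees} applies. Let $N=\max\{1,|\langle\lambda,\alpha_i\rangle|\}$. Each contributing tuple has exactly one entry $\alpha_0$, which we give the weight $N/M$ in Cayley's formula. The absolute values of the coefficients of degree $k$ in $\vartheta_\lambda$ then sum to at most
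\[
\sum_{s\ge1}\frac{N(N+Mk)^{s-1}}{s!}\,[t^k]\Bigl(n\sum_{j\ge1}\frac{t^j}j\Bigr)^s\le[t^k](1-t)^{-n(N+Mk)}\le e^{nN}R^k .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fan}]
Let $y$ be small, and put
\[
h:=\sum_{\gamma\in Q_+}y^\gamma h_\gamma .
\]
By Theorem \ref{thm:conv}(2), the Lipschitz constants of the terms are summable. So $h$ is Lipschitz and positively homogeneous, and its one-sided directional derivatives can be computed term by term. Its gradient at a general point $\theta$ is $v(\theta)$.

The same estimate gives $|\Omega(\gamma,v)|\le|\gamma|\log2$ for all the values and one-sided limits of $v$. Thus
\[
2^{-|\beta|}y^\beta\le Y_\xi\le(2R)^{-|\beta|}.
\]
By Theorem \ref{thm:conv}(1) and (2), the terms \eqref{eq:terms}, fully expanded in $y$, form an absolutely convergent series. So Proposition \ref{prop:jump} and \eqref{eq:sum} hold as numerical identities. In particular \eqref{eq:mcshane} holds.

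The series $\log f_\xi$ converges on the disc of radius $R^{-|\beta|}$, and hence so does $f_\xi$. The coefficients of $f_\xi$ are nonnegative integers, so $\log f_\xi(Y_\xi)\ge0$. If $\xi\in\D_k$, then $f_\xi$ has a nonconstant term of degree at most $k$. Consequently
\begin{equation}\label{eq:lower}
\log f_\xi(Y_\xi)\ge\log\bigl(1+(\min\nolimits_iy_i/2)^k\bigr)\qquad\text{for }\xi\in\D_k .
\end{equation}

By \eqref{eq:sum}, the derivative of $h$ along a general segment is nondecreasing. So $h$ is convex, and it is the support function of a compact convex set $K$. The face $K^\theta$ has support function $h'(\theta;\bullet)$. For general $\theta$ this face is the point $v(\theta)$. Since general points are dense, $K=\asso_y(B)$. For $\xi$ general on $\beta^\perp$, termwise differentiation shows that $K^\xi$ is the segment from $v(\xi^-)$ to $v(\xi^+)$. This proves (2) and (3).

It remains to prove (1). The gradient of the support function $h^{(k)}$ of $\asso^k(B)$ jumps only on $\D_k$, and by bounded multiples of $\beta^\vee$. By \eqref{eq:lower}, the function $h-\varepsilon h^{(k)}$ is therefore convex for some $\varepsilon>0$. So $\varepsilon\asso^k(B)$ is a Minkowski summand of $K$, and $K$ is $n$-dimensional. Two vectors that expose the same face of a Minkowski sum expose the same face of each summand. By Lemma \ref{lem:classes}, two vectors that expose the same face of $K$ lie in the same $\D$-class.

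Conversely, let $\theta_1$ and $\theta_2$ lie in the same $\D$-class. By Lemma \ref{lem:classes}, for each $k$ they lie in the relative interior of the same cone of the normal fan of $\asso^k(B)$. If $|\gamma|\le k$, then $h_\gamma$ is linear on the cones of this fan. Hence $h_\gamma'(\theta_1;\bullet)=h_\gamma'(\theta_2;\bullet)$ for every $\gamma$. Summing gives $h'(\theta_1;\bullet)=h'(\theta_2;\bullet)$, that is, $K^{\theta_1}=K^{\theta_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clusters}]
Let $x_1,\dots,x_n$ be the initial cluster variables and $p_1,\dots,p_n$ the frozen variables. Expand a cluster variable $x$ in a cluster $\x=\{x_1',\dots,x_n'\}$:
\[
x=\sum_{m\in\Z^n}q_m(p)\,(x')^m,\qquad q_m\in\Z_{\ge0}[p_1,\dots,p_n].
\]
At $p=0$, each cluster variable becomes the monomial in $x_1,\dots,x_n$ whose exponent is its $g$-vector. The $g$-vectors of $\x$ are a basis. So $q_m(0)=1$ for the unique $m$ with $g_x=\sum_im_ig_{x_i'}$.

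Now set $x_i=1$ and $p_i=y_i$. Each cluster variable becomes the value of its $F$-polynomial. Keeping only the term just found, we get
\[
\log F_x(y)\ge\sum_im_i\log F_{x_i'}(y)=\langle g_x,v_\x\rangle .
\]
Equality holds only if $x=(x')^m$.

Suppose that $x=(x')^m$. No $m_i$ is negative, since otherwise $x$ would not be Laurent in the cluster obtained by mutating $x_i'$. Expand in a cluster containing $x$. Each $x_i'$ with $m_i>0$ divides the unit $x$, so it is a Laurent monomial in that cluster. By the same argument its exponents are nonnegative. This forces $x\in\x$, and proves the first assertion of (1).

Let $\x_j$ be obtained from $\x$ by mutating $x_j'$. Then $v_{\x_j}-v_\x$ is orthogonal to $g_{x_i'}$ for $i\ne j$, and it pairs negatively with $g_{x_j'}$. So these $n$ vectors generate the cone dual to $-C_\x$. The set $K$ lies in the translate of this cone with apex $v_\x$, and it contains $v_\x$ and all the $v_{\x_j}$. Hence $v_\x$ is a vertex with normal cone $C_\x$, and each $x_i'$ defines a facet. The line through $v_\x$ and $v_{\x_j}$ is an intersection of supporting hyperplanes. The inequalities of the two exchanged variables cut it down to the segment between these points, which is therefore an edge. This proves (1).

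Let $y$ be small. Theorem \ref{thm:GHKK}(3) and \eqref{eq:v} give $v(\theta)=v_\x$ for general $\theta\in C_\x$. So $\asso_y(B)$ contains each $v_\x$. Its support function $h$ is linear on each $C_\x$, and $h(g_x)=\log F_x(y)$. It follows that $\asso_y(B)\subset\asso_y^{\rm cl}(B)$. A point $a\in\asso_y^{\rm cl}(B)$ satisfies $\langle\theta,a\rangle\le h(\theta)$ on every $C_\x$. If these cones have dense union, the inequality holds for all $\theta$ by continuity, and $a\in\asso_y(B)$.
\end{proof}

\section{Relation with the polytopes $\asso_c^f(W)$}\label{sec:stella}

Consider the coefficient-free cluster algebra of $B$. Assign positive values to one cluster, and denote by $x(q)>0$ the resulting value of each cluster variable $x$. Put $y_j=\prod_ix_i(q)^{b_{ij}}$. The separation formula of \cite{FZ4} shows that $\log x(q)-\log F_x(y)$ is a linear function of $g_x$. Hence
\begin{equation}\label{eq:intrinsic}
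\{a\in Q_\R\mid\langle g_x,a\rangle\le\log x(q)\text{ for all }x\}
\end{equation}
is a translate of $\asso_y^{\rm cl}(B)$. The numbers $\log x(q)$ do not depend on the initial seed. So one function on the set of cluster variables realizes the $g$-vector fans of all seeds at once, in every type.

Now let $(a_{ij})$ be a Cartan matrix of finite type with Weyl group $W$. Let $c=s_1\cdots s_n$ be a Coxeter element and $B=B(c)$ the associated acyclic matrix. By \cite{YZ}, the $g$-vectors are weights of the form $c^m\omega_i$. The variable with $g$-vector $c^m\omega_i$ appears in position $i$ after $m$ rounds of the mutations $1,\dots,n$. Let $i\mapsto i^*$ be the diagram involution induced by $-w_0$. The polytope $\asso_c^f(W)$ of \cite{St} is defined by the inequalities $\langle c^m\omega_i,a\rangle\le f(i)$, where $f$ satisfies
\begin{equation}\label{eq:stella}
f(i)=f(i^*),\qquad\sum_ia_{ij}f(i)>0\quad\text{for all }j.
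\end{equation}

\begin{proposition}
The equations
\begin{equation}\label{eq:fixed}
e^{2f(j)}=1+\prod_{i\ne j}e^{-a_{ij}f(i)}\qquad(j=1,\dots,n)
\end{equation}
have a unique real solution $f$, and it satisfies \eqref{eq:stella}. For $x_i(q)=e^{f(i)}$, the set \eqref{eq:intrinsic} is $\asso_c^f(W)$.
\end{proposition}

\begin{proof}
The solutions are the fixed points of the map
\[
f\longmapsto\Bigl(\tfrac12\log\bigl(1+\exp\textstyle\sum_{i\ne j}|a_{ij}|f(i)\bigr)\Bigr)_j .
\]
In finite type there is a positive vector $u$ with $\sum_{i\ne j}|a_{ij}|u_i<2u_j$ for all $j$. The map is a contraction for the norm $\max_j|f(j)|/u_j$, so it has a unique fixed point. Uniqueness gives $f(i)=f(i^*)$. Dropping the summand $1$ in \eqref{eq:fixed} gives the inequalities in \eqref{eq:stella}.

Each mutation in the sequence $1,\dots,n,1,\dots$ takes place at a source or a sink. Its exchange relation is
\[
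x_jx_j'=1+\prod_{i\ne j}x_i^{-a_{ij}} .
\]
By \eqref{eq:fixed}, the new variable has the same value at $q$ as the old one. So $\log x(q)=f(i)$ whenever $g_x=c^m\omega_i$.
\end{proof}

\end{document}
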